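\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tpred}{t_{\mathrm{pred}}}
\newcommand{\Patrascu}{P\v{a}tra\c{s}cu}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Optimal Orthogonal Point Location in Every Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the query complexity of \emph{orthogonal point location} among $n$ disjoint axis-aligned boxes, with linear space, in every fixed dimension $d$.

\begin{itemize}
\item {\bf Word RAM.} For coordinates in $\{0,\dots,U-1\}$ we obtain $O(\log\log U)$ worst-case query time. More precisely, a query costs $O(1)$ predecessor searches plus $O(\log\log_w n)$ time, which is \emph{optimal} for all $d\ge2$, $U\ge n$, and word sizes $w$. The previous bounds, due to Chan, Nekrich, Rahul, and Tsakalidis [ICALP 2018], were $O(\log_w n)$ in 3-d, $O(\log_w^2 n)$ in 4-d, and $O(\log^2\log U)$ for 3-d subdivisions.

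\item {\bf Pointer machine and I/O model.} We obtain \emph{optimal} $O(\log n)$ query time on the arithmetic pointer machine and $O(\log_B n)$ query cost in the I/O model. These bounds were known for $d\le3$; for larger $d$, the best pointer machine bound was $O(\log^{d-2}n)$.
\end{itemize}

Our method searches for the \emph{shape} of the box containing the query point. Disjointness and a Ramsey-type lemma show that one hash table lookup can always rule out a constant fraction of the remaining shapes. Linear space comes from a cascade of compressed versions of this search.
\end{abstract}

\section{Introduction}

In the \emph{orthogonal point location} problem, $n$ pairwise disjoint axis-aligned boxes in $d$ dimensions are to be stored so that, for a query point $q$, we can return the box containing $q$ or report that there is none. In the known solutions, every dimension beyond the third costs about a logarithmic factor in query time. We show that no such loss is necessary.

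Throughout, $d$ is a constant, and hidden constants may depend on it. We write $[m]=\{0,\dots,m-1\}$, and $\log\log_w n$ stands for $\log(2+\log_w n)$. Queries are deterministic, query bounds are worst-case, and preprocessing time is not counted. Appendix~\ref{app:models} describes the models.

\subsection{Orthogonal point location}

\subparagraph*{Arbitrary disjoint boxes.}
The planar problem has linear-space solutions with $O(\log n)$ query time on a pointer machine~\cite{k83,st86}, and with $O(\log\log U)$ query time on the word RAM for coordinates in $[U]$, the latter due to Chan~\cite{c13}. In 3-d, Rahul~\cite{r15} achieved $O(\log^{3/2}n)$ time. The work closest to ours is that of Chan, Nekrich, Rahul, and Tsakalidis~\cite{cnrt}. Their linear-space 3-d structure answers queries in $O(\log n)$ time on the arithmetic pointer machine, $O(\log_B n)$ I/Os, and $O(\log_w n)$ time on the word RAM. They left open whether the last bound is optimal. Their method cannot improve on it as it stands, because it calls 2-d rectangle stabbing, which needs $\Omega(\log_w n)$ time with near-linear space~\cite{p11}.

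Let $\tpred(n,U)$ be the optimal time for predecessor search among $n$ keys from $[U]$ with $O(n)$ words of space. It is $O(\min\{\log\log_w U,\ \log_w n\})$~\cite{pt06}.

\begin{itemize}
\item In the word RAM model, we give a linear-space structure with query time
\[O\bigl(\tpred(n,U)+\log\log_w n\bigr)\]
in every fixed dimension (Theorem~\ref{thm:ram}). This is \emph{optimal} for $d\ge2$ and $U\ge n$ (Theorem~\ref{thm:lower}).
\end{itemize}

For example, if $w=\Theta(\log n)$, the 3-d query time drops from $O(\log n/\log\log n)$ to $O(\log\log n)$.

\subparagraph*{Subdivisions.}
Doubly logarithmic bounds in higher dimensions were known for special inputs. These include fat boxes~\cite{il00} and orthogonal binary space partitions~\cite{c13}. For boxes that fill 3-d space, the method of de Berg, van Kreveld, and Snoeyink~\cite{bks95}, as improved in~\cite{c13,cnrt}, gives $O(\log^2\log U)$ time with linear space.

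\begin{itemize}
\item Theorem~\ref{thm:ram} lowers this to $O(\log\log U)$, with no need for the boxes to fill space.
\end{itemize}

\subparagraph*{Higher dimensions.}
For $d\ge4$, interval trees on top of the 3-d structure give $O(\log^{d-2}n)$ time on the pointer machine. For $d=4$, the word RAM bound was $O(\log_w^2n)$~\cite{cnrt}. In addition to the word RAM result above, we prove the following.

\begin{itemize}
\item In every fixed dimension, we give linear-space structures with $O(\log n)$ query time on the arithmetic pointer machine and $O(\log_B n)$ query cost in the I/O model (Theorem~\ref{thm:other}). Both match the cost of searching in one dimension.
\end{itemize}

\subsection{Our techniques}

\subparagraph*{Searching for the shape.}
Suppose for the moment that the boxes are products of dyadic intervals. There are only $O(\log^d U)$ shapes, and once the shape of the answer is known, hashing finds the answer. Consider a dyadic cell $C$ containing $q$, and split the coordinates into two sets $J$ and $J'$. A box that crosses $C$ in all directions of $J$ must meet any box that crosses $C$ in all directions of $J'$. Hence one stored bit rules out either the shapes that are long in $J$ or the shapes that are long in $J'$.

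We can afford this bit only for cells that contain a box. However, if $C$ contains no box, then we rule out a third group: the shapes that fit inside $C$. We show that $C$ and $J$ can always be chosen so that \emph{each of the three groups} holds a constant fraction of the remaining shapes. The number $m$ of candidate shapes therefore obeys
\[Q(m)\le Q((1-\gamma)m)+O(1)\implies Q(\log^d U)=O(\log\log U).\]
No stabbing query and no lower-dimensional query is involved.

\subparagraph*{Linear space.}
This search stores each box polylogarithmically many times. To avoid that, we keep the full name of a cell only if the cell holds many boxes. A cell with few boxes just lists their shapes, and a shape takes only $O(\log\log n)$ bits. The search then returns a short list of shapes instead of the answer. We repeat it on this list with a lower threshold, and so on. Each repetition is less efficient but has fewer candidates, and the total time has the form
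\[\sum_{k\ge1} k^{O(1)}\,2^{-k}\log\log n=O(\log\log n).\]

\subparagraph*{Sources of the ideas.}
Hashing on vectors of prefix lengths, with markers and precomputed answers, is the \emph{tuple space search} of Srinivasan, Suri, and Varghese~\cite{ssv99}. Warkhede, Suri, and Varghese~\cite{wsv01} used it for conflict-free filters in 2-d. Our disjointness test generalizes arguments in~\cite{bks95,c13,cnrt}, and resembles the use of disjoint rectangles in communication complexity~\cite{auy83}. Lemma~\ref{lem:groups} is a version, allowing ties, of the positive-fraction Erd\H{o}s--Szekeres theorem (see~\cite{sz22}). Two devices are taken from~\cite{cnrt}: packing keys whose lengths decrease geometrically, and dropping a coordinate for boxes that touch a common slab boundary.

\section{Orthogonal Point Location in Near-Linear Space}\label{sec:basic}

\subparagraph*{Preliminaries.}
We use the following known structures for a static set of $m\ge1$ keys from $[M]$. Each answers a query with $O(1)$ operations on $O(\log M)$-bit integers.

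\begin{lemma}\label{lem:hash}
\begin{enumerate}
\item[(a)] {\rm (Fredman, Koml\'os, and Szemer\'edi~\cite{fks84})} There is a dictionary of $O(m\log M)$ bits that stores $O(\log M)$ bits of data with each key.
\item[(b)] {\rm (Hagerup and Tholey~\cite{ht01})} There is a function of $O(m+\log\log M)$ bits that maps the keys bijectively to $[m]$. Its value on other inputs is arbitrary.
\item[(c)] {\rm (Raman, Raman, and Rao~\cite{rrr07})} There is a dictionary of $\log\binom Mm+O(m+\log\log M)$ bits that tests membership and returns the rank of a member.
\end{enumerate}
\end{lemma}

By rank space reduction, which costs $O(1)$ predecessor searches per query, we may assume that the boxes are products of intervals of integers in $[4n+1]$.

Write coordinates as $L$-digit numbers in a base $b$ that is a power of two. For a \emph{level} $\ell\in\{0,\dots,L\}$, let $I_\ell(x)$ be the \emph{level-$\ell$ interval} of all integers whose first $\ell$ digits agree with those of $x$. A \emph{type} is a vector $p$ of $d$ levels, and $C_p(q)=\prod_j I_{p_j}(q_j)$ is the \emph{cell} of type $p$ containing $q$. Vectors are compared coordinatewise.

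A box $R=\prod_jR_j$ is \emph{anchored} if each $R_j$ is a nonempty suffix of an interval of some level $\tau_j$. We fix such a type $\tau(R)$ for each anchored box. The cell of type $\tau(R)$ containing $R$ is its \emph{frame}, and the minimum point $v(R)$ of $R$ is its \emph{corner}. An anchored box contains the maximum point of its frame, so disjoint anchored boxes have distinct frames.

It suffices to handle anchored boxes. Given an interval of more than one point, take the smallest level interval containing it and cut at the boundaries of the next level. This produces at most $b$ parts, each a suffix or a prefix of a level interval. Thus a box splits into at most $b^d$ parts. Sort the parts into $2^d$ families according to the coordinates in which they are prefixes, and apply the reflection $x\mapsto b^L-1-x$ in those coordinates. Each family is now anchored, and we query all of them.

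In all correctness proofs we assume that $q$ lies in a box $R^*$, since every box is tested against $q$ before it is reported. Let $\tau^*=\tau(R^*)$, and let $u_j$ be the length of the longest common prefix of $q_j$ and $v_j(R^*)$. Both points lie in the frame, so $u\ge\tau^*$.

A \emph{pattern} is a partition $\pi=(J,J',E)$ of $\{1,\dots,d\}$ into three possibly empty sets. A box $R$ is a \emph{$\pi$-witness} for a cell $C$ if
\[R_j\supseteq C_j\ \ (j\in J),\qquad R_j\cap C_j\ne\emptyset\ \ (j\in J'),\qquad \max C_j\in R_j\ \ (j\in E).\]

\begin{lemma}\label{lem:test}
Let $C=C_p(q)$ and $\pi=(J,J',E)$.
\begin{enumerate}
\item[(a)] If $p\le u$, then $C$ contains $v(R^*)$.
\item[(b)] If $u_j<p_j$ for all $j\in J$ and $\tau^*_j\le p_j$ for all $j\in E$, then $R^*$ is a $\pi$-witness for $C$.
\item[(c)] If $u_j<p_j$ for all $j\in J'$ and $\tau^*_j\le p_j$ for all $j\in E$, then no box other than $R^*$ is a $\pi$-witness for $C$.
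\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the definition of $u$. If $\tau_j^*\le p_j$, then $C_j$ lies in the $j$-th interval of the frame and contains $q_j\ge v_j(R^*)$, so $\max C_j\in R_j^*$. If moreover $u_j<p_j$, then $C_j$ does not contain $v_j(R^*)$, so $C_j\subseteq R^*_j$. Since $q_j\in C_j\cap R_j^*$ for all $j$, part (b) follows.

For (c), let $R$ be a witness. For $j\in J$, both $R_j$ and $R^*_j$ contain $q_j$. For $j\in J'$, the interval $R_j$ meets $C_j\subseteq R_j^*$. For $j\in E$, both contain $\max C_j$. Thus $R$ meets $R^*$, and so $R=R^*$.
\end{proof}

The next lemma supplies the three groups.

\begin{lemma}\label{lem:groups}
There is a constant $\gamma=\gamma(d)>0$ with the following property. For any finite nonempty set $\cA$ and any map $\sigma:\cA\to\mathbb Z^d$, there are subsets $X,Y,Z\subseteq\cA$, not necessarily disjoint and each of size at least $\gamma|\cA|$, and a pattern $(J,J',E)$, such that for all $x\in X$, $y\in Y$, $z\in Z$,
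\[\sigma_j(x)<\sigma_j(y)\ \ (j\in J),\qquad \sigma_j(z)<\sigma_j(y)\ \ (j\in J'),\qquad \sigma_j(x)=\sigma_j(y)=\sigma_j(z)\ \ (j\in E).\]
\end{lemma}

\begin{proof}
We first show that any two nonempty sets $F,G\subseteq\cA$ can be shrunk, each keeping at least a quarter of its elements, so that one of the relations $<,=,>$ holds between all values of $\sigma_j$ on $F$ and all values on $G$. Let $\alpha$ and $\beta$ be median values on $F$ and $G$. If $\alpha<\beta$, keep the values at most $\alpha$ in $F$ and at least $\beta$ in $G$. The case $\alpha>\beta$ is symmetric. Let $\alpha=\beta$. If at least a quarter of $F$ is strictly below $\alpha$, keep that part and the part of $G$ that is at least $\alpha$. There are three symmetric cases. If none of the four applies, at least half of each set has value $\alpha$, and we keep those parts.

By Ramsey's theorem, there is a $k=k(d)$ such that every coloring of the pairs of $[k]$ with $3^d$ colors has a monochromatic triple. Start with $k$ copies of $\cA$, and apply the shrinking step to every pair of copies in every coordinate. Relations already established survive later steps, and each copy keeps a fraction at least $\gamma=4^{-dk}$. Color each pair $i<i'$ by its vector of relations. Let $X,Y,Z$ be a monochromatic triple, in order, and let $J$, $J'$, $E$ be the coordinates with relation $<$, $>$, $=$, respectively.
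\end{proof}

\subparagraph*{Data structure.}
Store every cell that contains the corner of some box in a dictionary (Lemma~\ref{lem:hash}(a)). With each such cell and each pattern $\pi$, store a pointer to a $\pi$-witness, if one exists.

\subparagraph*{Query algorithm.}
We maintain a set $\cA$ of candidates for $u$, initially the set of all types. While $\cA\ne\emptyset$, apply Lemma~\ref{lem:groups} with $\sigma$ the identity, obtaining $X,Y,Z$ and $\pi$. Put $p_j=\min_{y\in Y}y_j$ and look up $C=C_p(q)$.
\begin{enumerate}
\item If $C$ is not in the dictionary, delete $Y$ from $\cA$.
\item If $C$ is present and has no $\pi$-witness, delete $X$.
\item Otherwise, test the stored witness. If it contains $q$, report it and stop. If not, delete $Z$.
\end{enumerate}
If $u\in X\cup Z$, then $\tau_j^*\le u_j=p_j$ for $j\in E$. So parts (a), (b), (c) of Lemma~\ref{lem:test} show that $u$ is not deleted in cases 1, 2, 3, respectively. Hence $R^*$ is reported before $\cA$ becomes empty.

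\subparagraph*{Query time and space analysis.}
Every round deletes a $\gamma$ fraction of $\cA$, so there are $O(\log(L+1))$ rounds. The choice of $(p,\pi)$ depends only on which cases occurred earlier. We precompute all these choices in a ternary decision tree with $(L+1)^{O(1)}$ nodes, so that a round takes $O(1)$ time. There are at most $b^dn$ anchored boxes, and each corner lies in $(L+1)^d$ cells. Taking $L=\lceil\log_b(4n+1)\rceil$ gives the following.

\begin{theorem}\label{thm:basic}
Let $b$ be a power of two with $2\le b=O(n)$. Point location among $n$ disjoint boxes in rank space can be solved on the word RAM with $O(nb^d\log^{d+1}n)$ bits of space and $O(\log\log_b n)$ query time.
\end{theorem}

\section{Orthogonal Point Location in Linear Space}\label{sec:linear}

We now achieve $O(n\log n)$ bits and $O(\log\log n)$ time. Take $b=2$. Let $H=2^\lambda$ be the least power of two with $2^{H-1}\ge4n+1$, and put $L=H-1$. Thus the set of levels is $[H]$, we have $H=\Theta(\log n)$, and a type takes $d\lambda$ bits. We may assume that $n$, and hence $\lambda$, exceeds a suitable constant. We work with one family of at most $n$ anchored boxes.

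Store the frames in a dictionary of $O(nH)$ bits. Given a type $\tau$, we can then test in $O(1)$ time whether there is a box with frame $C_\tau(q)$ that contains $q$. It therefore suffices to compute a list of $O(\lambda)$ types that includes $\tau^*$.

We do this with a sequence of \emph{filters}. A filter receives a list of types including $\tau^*$ and outputs another such list. It has an integer parameter $a\ge1$. We put
\[s=4d,\qquad \Delta=2^{dsa},\]
and require $6dsa\le\lambda$, that is, $\Delta^3\le\sqrt H$.

\subsection{Preliminaries}

We build a hierarchy on the set of \emph{levels}. Let $e_0=0$ and
\[e_{i+1}=\min\bigl\{\lambda,\ e_i+\max\{a,\lfloor e_i/s\rfloor\}\bigr\},\]
and let $h$ be the first index with $e_h=\lambda$. Then $e_s=sa$ and $h>s$. From index $s$ on, the sequence grows by a factor of at least $1+1/(2s)$ per step until it reaches $\lambda$. Hence $h=O(\log(\lambda/a))$.

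Let $\Gamma_i$ be the set of multiples of $H/2^{e_i}$ in $[H]$, so that $\{0\}=\Gamma_0\subset\dots\subset\Gamma_h=[H]$. The elements of $\Gamma_i$ are the first elements of the \emph{$i$-blocks}, which partition $[H]$ into intervals of length $H/2^{e_i}$. We write $\lfloor\ell\rfloor_i$ and $\lceil\ell\rceil_i$ for $\ell$ rounded down and up to a multiple of $H/2^{e_i}$.

A level $\ell$ is \emph{canonical} for a level $t$ if, for some $i\ge1$, we have $\ell\in\Gamma_i$ and $\ell$ lies in the same $(i-1)$-block as $t$. For types, rounding and being canonical are defined coordinatewise.

\begin{lemma}\label{lem:can}
Let $t\in[H]$.
\begin{enumerate}
\item[(a)] If $\ell$ is canonical for $t$, then so is $\lfloor\ell\rfloor_i$ for every $i\ge1$.
\item[(b)] If $s<i\le h$ and $e=e_{i-1}$, then at most $(e+1)2^{e/s}$ levels in $\Gamma_i$ are canonical for $t$.
\item[(c)] For any level $y$, the least level $\ell\ge y$ that is canonical for $t$, if it exists, is one of $\lceil y\rceil_1,\dots,\lceil y\rceil_h$.
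\item[(d)] For any level $t'\ge t$, there is a $g\in\{1,\dots,h\}$ such that $\lceil t\rceil_g\le t'$ and every level in $\Gamma_g\cap[t,t']$ is canonical for $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a level $\ell$, let $k\ge1$ be the least index with $\ell\in\Gamma_k$. Since the blocks are nested, $\ell$ is canonical for $t$ exactly when it shares a $(k-1)$-block with $t$.

(a) If $i\ge k$, then $\lfloor\ell\rfloor_i=\ell$. Otherwise $\ell$ and $t$ share an $i$-block, and its first element $\lfloor\ell\rfloor_i$ is canonical for $t$.

(b) Each $k\le i$ accounts for at most $2^{e_k-e_{k-1}}$ canonical levels. We have $e_k-e_{k-1}\le e/s$ because $e\ge sa$, and we have $i\le e+1$.

(c) If $\ell=0$, then $y=0$ and the claim holds. Otherwise $\ell\notin\Gamma_{k-1}$, so the element of $\Gamma_k$ preceding $\ell$ lies in the same $(k-1)$-block. That element is canonical, hence smaller than $y$. Thus $\ell=\lceil y\rceil_k$.

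(d) Take the least $g\ge1$ with $\lceil t\rceil_g\le t'$; the value $h$ qualifies. If $g>1$, then $[t,t']$ contains no element of $\Gamma_{g-1}$, so it lies in one $(g-1)$-block. The same conclusion is trivial for $g=1$.
\end{proof}

\subsection{Compressed probes}

The following structure replaces the dictionary of Section~\ref{sec:basic}.

\begin{lemma}\label{lem:probe}
There is a structure of $O\bigl(n(H2^{-a}+\lambda\sqrt H)\bigr)$ bits that, given $q$, a type $p$, and a pattern $\pi$, does one of the following in $O(h)$ time.
\begin{enumerate}
\item[(I)] It returns a list of at most $\Delta^2$ types. The list includes $\tau(R)$ for every box $R$ such that $v(R)\in C_p(q)$ and $p$ is canonical for $\tau(R)$.
\item[(II)] It decides whether $C_p(q)$ has a $\pi$-witness and, if so, returns the type of one.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Data structure.} A \emph{top cell} is a cell whose type lies in $\Gamma_s^d$. There are $\Delta$ such types. The top cell of a cell $C$ of type $p$ is the cell of type $\lfloor p\rfloor_s$ containing $C$. A top cell is \emph{heavy} if it contains more than $\Delta^2$ corners, and \emph{light} otherwise. We store three things.

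\begin{enumerate}
\item \emph{Light cells.} Build the function of Lemma~\ref{lem:hash}(b) on the light top cells that contain a corner. It indexes a table in which each such cell lists the types of the boxes with corner in it, padded arbitrarily to $\Delta^2$ types. The names of these cells are not stored.

\item \emph{Heavy cells.} The set $\cD_s$ of heavy top cells is stored in a dictionary, together with their ranks.

\item \emph{Cells below heavy cells.} For $s<i\le h$, let $\cD_i$ consist of the cells $C$, of any type $p\in\Gamma_i^d$, such that the top cell of $C$ is heavy and $C$ contains the corner of a box $R$ with $p$ canonical for $\tau(R)$. The \emph{parent} of $C$ is the cell of type $\lfloor p\rfloor_{i-1}$ containing it. By Lemma~\ref{lem:can}(a), the parent belongs to $\cD_{i-1}$. The key of $C$ consists of the rank of its parent in $\cD_{i-1}$, the type $p$, and the bits by which the $d$ prefixes defining $C$ extend those of its parent. Store these keys using Lemma~\ref{lem:hash}(c). An array indexed by rank in $\cD_h$ gives, for each pattern, the type of a witness or the fact that there is none.
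\end{enumerate}

\emph{Query algorithm.} If the top cell of $C_p(q)$ is not in $\cD_s$, hash it and return the list found. This satisfies (I). Indeed, if the top cell contains no corner, then any list will do, and we return the empty list should the hash evaluation fail.

Otherwise, look up $C_{\lfloor p\rfloor_i}(q)$ in $\cD_i$ for $i=s+1,\dots,h$, using each rank to form the next key. If all lookups succeed, we have reached $C_p(q)$ and can answer as in (II). If one fails, then $C_p(q)\notin\cD_h$, and the empty list satisfies (I).

\emph{Space analysis.} At most $n\Delta$ top cells contain a corner, so item 1 takes $O(n\Delta^3\lambda)=O(n\lambda\sqrt H)$ bits. At most $n/\Delta$ are heavy, so item 2 takes $O(nH/\Delta)$ bits.

For item 3, fix $i$ and let $e=e_{i-1}$. By Lemma~\ref{lem:can}(b) and the choice $s=4d$, both $|\cD_i|$ and $|\cD_{i-1}|$ are at most
\[N=n(e+1)^d2^{e/4}=O(n2^{e/2}).\]
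Apart from the rank of the parent, a key has $\beta=d(\lambda+H/2^e)$ bits. So we store at most $N$ keys from a universe of size $N2^\beta$, which takes
\[O(N\beta)=O\bigl(n(\lambda2^{e/2}+H2^{-e/2})\bigr)\]
bits. The values of $e$ are distinct integers between $sa$ and $\lambda$, so the sum over $i$ is $O(n(\lambda\sqrt H+H2^{-sa/2}))$. The witness array takes $O(\lambda|\cD_h|)=O(n\lambda\sqrt H)$ bits.
\end{proof}

\subsection{One filter}

\subparagraph*{Query algorithm.}
Let $T$ be the input list. The output list is initially empty. We run the following search once for each vector $g\in\{1,\dots,h\}^d$. Put
\[\Lambda_j=\{\lceil\tau_j\rceil_{g_j}:\tau\in T\}\cap[H].\]
A \emph{candidate} is a pair $(\tau,\sigma)$ with $\tau\in T$ and $\sigma\in\prod_j\Lambda_j$, such that $\sigma\ge\tau$ and $\sigma$ is canonical for $\tau$. Let $\cA$ be the set of all candidates, so $|\cA|\le|T|^{d+1}$.

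While $\cA\ne\emptyset$, perform a \emph{round}. Apply Lemma~\ref{lem:groups} to the map $(\tau,\sigma)\mapsto\sigma$, obtaining $X,Y,Z$ and $\pi=(J,J',E)$. Let $y_j\in\Lambda_j$ be the least value of $\sigma_j$ on $Y$. Each $(\tau,\sigma)\in Y$ \emph{proposes} the type whose $j$-th entry is the least level that is at least $y_j$ and canonical for $\tau_j$. This type lies between $y$ and $\sigma$. By Lemma~\ref{lem:can}(c), at most $h^d$ different types are proposed. Let $p$ be a most frequent one, and let $Y'\subseteq Y$ be the candidates proposing it. Call Lemma~\ref{lem:probe} with $q,p,\pi$.
\begin{enumerate}
\item If it returns a list, append the list to the output and delete $Y'$ from $\cA$.
\item If it reports that there is no witness, delete $X$.
\item If it returns the type of a witness, append that type to the output and delete $Z$.
\end{enumerate}

\begin{lemma}\label{lem:filter}
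The filter performs $O(h^{2d}\log(2+|T|))$ rounds, each appending at most $\Delta^2$ types. If $\tau^*\in T$, then the output includes $\tau^*$.
\end{lemma}

\begin{proof}
There are $h^d$ searches, and every round deletes a fraction at least $\gamma/h^d$ of $\cA$. This gives the number of rounds.

Choose $g_j$ by Lemma~\ref{lem:can}(d) with $t=\tau_j^*$ and $t'=u_j$, and consider the search for this $g$. Let $\sigma_j^*$ be the largest element of $\Lambda_j$ that is at most $u_j$. It exists and is at least $\tau_j^*$, because $\lceil\tau_j^*\rceil_{g_j}$ belongs to $\Lambda_j$ and is at most $u_j$. It is canonical for $\tau_j^*$ by the choice of $g_j$. Thus $(\tau^*,\sigma^*)$ is a candidate, and
\begin{equation}\label{eq:true}
\tau^*\le\sigma^*\le u,\qquad\text{and every element of $\Lambda_j$ that exceeds $\sigma_j^*$ also exceeds $u_j$.}
\end{equation}
Consider the round in which this candidate is deleted.

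In case 1 it lies in $Y'$. Then $p$ is canonical for $\tau^*$ and $p\le\sigma^*\le u$. By Lemma~\ref{lem:test}(a), $v(R^*)\in C_p(q)$, so the returned list includes $\tau^*$.

In cases 2 and 3 it lies in $X$ or $Z$, so $\tau_j^*\le\sigma_j^*=y_j\le p_j$ for all $j\in E$. In case 2 we have $\sigma_j^*<y_j$ for $j\in J$, and \eqref{eq:true} gives $u_j<y_j\le p_j$. Then $R^*$ is a witness by Lemma~\ref{lem:test}(b), so this case cannot occur. In case 3 we get $u_j<p_j$ for $j\in J'$ in the same way. By Lemma~\ref{lem:test}(c) the witness is $R^*$, and $\tau^*$ is appended.
\end{proof}

\subsection{The cascade}

Let $a_1=\Theta(\lambda)$ be the largest power of two with $6dsa_1\le\lambda$. We run the filters with parameters $a=a_1,a_1/2,\dots,1$. The first receives all $H^d$ types, and each later one receives the output of its predecessor. By Lemma~\ref{lem:filter}, the final list includes $\tau^*$.

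\subparagraph*{Query time analysis.}
Suppose first that the pair $(p,\pi)$ of each round can be chosen in $O(1)$ time, so that a round costs $O(h)$ time. We claim that every filter takes $O(\lambda)$ time, and in particular at most $\lambda^2$ rounds.

For the first filter, $h=O(1)$ and $\log|T|=d\lambda$, so the claim holds. For a later filter with parameter $a$, induction gives $|T|\le\lambda^22^{4dsa}$. Its time is therefore
\[O\bigl((a+\log\lambda)\log^{2d+1}(\lambda/a)\bigr)=O(\lambda),\]
with a constant that does not depend on $a$. This proves the claim. Summing the left side over $a=a_1/2^k$ bounds the total time by
\[O\Bigl(\sum_{k\ge0}\frac{\lambda}{2^k}(k+1)^{2d+1}+\log^{2d+3}\lambda\Bigr)=O(\lambda).\]
The last filter has $\Delta=O(1)$, so it outputs $O(\lambda)$ types, as required.

It remains to choose $(p,\pi)$ quickly. Every output list has at most $\lambda^2\Delta^2\le\lambda^2H^{1/3}$ types, and so occupies at most $\sqrt H$ bits. It fits in a word, and appending to it takes $O(1)$ time. The choices made by a filter depend only on $a$, on $T$, and on which of the three cases occurred in earlier rounds. For each $a$ and each input list of admissible length, we precompute them in a ternary decision tree of depth at most $\lambda^2$. The first filter needs a single tree, and the later ones find theirs in a table indexed by the packed list $T$.

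\subparagraph*{Space analysis.}
The decision trees take $2^{O(\sqrt H+\lambda^2)}=o(n)$ bits in all. By Lemma~\ref{lem:probe}, the filters take
\[O\Bigl(n\sum_a\bigl(H2^{-a}+\lambda\sqrt H\bigr)\Bigr)=O(nH)=O(n\log n)\]
bits. We can now state the main result.

\begin{theorem}\label{thm:ram}
For every fixed $d$, point location among $n$ disjoint axis-aligned boxes in $[U]^d$, where $n\le U\le2^w$, can be solved on the word RAM with $O(n)$ words of space and query time
\[O\bigl(\tpred(n,U)+\log\log_w n\bigr)\ \le\ O\bigl(\min\{\log\log_wU,\ 1+\log_wn\}\bigr).\]
\end{theorem}

\begin{proof}
Rank space reduction costs $O(\tpred(n,U))$ time and $O(n)$ words. If $w<\log^{2d+2}n$, then $\log\log_wn=\Theta(\log\log n)$, and we use the structure of this section. Otherwise we use Theorem~\ref{thm:basic} with $b=\Theta(\min\{w,n\}^{1/(2d)})$. It takes $O(n\sqrt w\log^{d+1}n)=O(nw)$ bits and $O(\log\log_wn)$ time.
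\end{proof}

\subsection{Optimality}

\Patrascu\ and Thorup~\cite{pt06} determined $\tpred$ up to a constant factor for all parameters. Their upper bounds hold on the word RAM, and their lower bounds hold for deterministic queries in the cell-probe model. In particular, their formula gives $\Theta(\log\log_wn)$ for $\Theta(n)$ keys from $[n^2]$. (If such a key does not fit in a word, double $w$; this only strengthens the model.)

\begin{theorem}\label{thm:lower}
Let $d\ge2$ and $n\le U\le2^w$. Any structure of $O(n)$ words for point location among at most $n$ disjoint boxes in $[U]^d$ needs $\Omega(\tpred(n,U)+\log\log_wn)$ time for a deterministic query, even if the boxes fill $[U]^d$.
\end{theorem}

\begin{proof}
We use two standard reductions. A set of keys in $[U]$ cuts the first axis into intervals, and locating a point among the resulting slabs finds a predecessor. This gives the first term. For the second, lay out $[n^2]$ row by row on an $n\times n$ grid. A set of $\Theta(n)$ keys cuts it into intervals, each a union of at most three rectangles. Extend these rectangles along the other axes, and fill the rest of $[U]^d$ with $O(1)$ boxes. Point location again finds a predecessor.
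\end{proof}

\section{Other Models}\label{sec:other}

On a pointer machine, a lookup in a large dictionary costs $\Theta(\log n)$ time, so simulating Theorem~\ref{thm:ram} would lose a $\log\log n$ factor. We use instead a recursion in which most lookups go to small dictionaries.

\subparagraph*{Preliminaries.}
A \emph{nested structure of width $L$} is a string of $2^{O(L)}$ bits together with a query procedure. One invocation of the procedure reads $O(1)$ fields of $O(L)$ bits from the string, performs $O(1)$ operations on $O(L)$-bit integers, and makes $O(1)$ calls to nested structures of width at most $L$ that are stored as substrings. The hidden constants are the same throughout the recursion. The structure is \emph{thin} if, for every $x\ge1$, a query causes $O(\sqrt{L/x})$ invocations of width at least $x$.

\begin{lemma}\label{lem:veb}
For $m\ge1$ keys in $[2^L]$, there is a thin nested structure of width $L$ and $O(mL)$ bits that counts the keys not exceeding a query value.
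\end{lemma}

\begin{proof}
This is the van Emde Boas recursion~\cite{veb77}. For $L>1$, group the keys by their high halves. A dictionary stores, for each group, its minimum key, the rank of that key, and the position of a recursive structure on the low halves of the other keys of the group, if there are any. One more recursive structure holds the distinct high halves, and an array holds the prefix sums of the group sizes.

A query makes at most one call, of width at most $\lceil L/2\rceil$: to its own group if that exists, and to the high halves otherwise. Each key is charged to exactly one recursive structure. So the number of bits per key satisfies $S(L)\le S(\lceil L/2\rceil)+O(L)$, which gives $S(L)=O(L)$.
\end{proof}

\begin{lemma}\label{lem:nested}
For $m\ge1$ disjoint boxes in $[2^L]^d$, there is a thin nested structure of width $L$ and $O(mL)$ bits for point location.
\end{lemma}

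\begin{proof}
Since $m\le2^{dL}$, such a string has length $2^{O(L)}$. We use induction on $d$ and then on $L$. Let $K$ be a large constant power of two, chosen below. If $d=0$, or if $L$ is at most a constant depending on $d$ and $K$, we scan the $O(1)$ boxes.

Otherwise let $\eta=\lceil L/K\rceil$. To define cells, we pad coordinates with leading zeros to $K\eta$ bits; substructures of width $L$ receive the original coordinates. Split the boxes into $2^d$ anchored families with $b=2$, and consider one family. The \emph{coarse} levels are $0,\eta,\dots,K\eta$, and the \emph{class} of a box $R$ is the vector $\lfloor\tau(R)/\eta\rfloor$.

\emph{Data structure.} There are three components. Each is accessed through a dictionary, and empty substructures are omitted.
\begin{enumerate}
\item \emph{Slab structures.} For each coordinate $j$, coarse level $\ell$, and level-$\ell$ interval $I$, take the boxes $R$ with $\tau_j(R)\le\ell$ and $v_j(R)\in I$. All of them have $\max I\in R_j$, so their projections along coordinate $j$ are disjoint. Store the projections in a $(d-1)$-dimensional structure of width $L$.

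\item \emph{Heavy cells.} A cell of type $\eta p$, with $p\in[K]^d$, is \emph{heavy} if it contains more than $2^{d\eta}$ corners. For each of its $2^{d\eta}$ subcells of type $\eta(p+\mathbf1)$ and each pattern, store a witness if one exists. This makes $O(K^dm)$ entries in total.

\item \emph{Recursive structures.} Let $Q$ be a product of $d$ dyadic subintervals of $[K]$, with minimum point $p$, and let $C$ be a cell of type $\eta p$ that is not heavy. Let $S(Q,C)$ be the set of boxes with class in $Q$ and corner in $C$. It has at most $2^{d\eta}$ boxes. Reduce it to rank space using Lemma~\ref{lem:veb}, and store it recursively with width $L'=d\eta+3$. A box belongs to at most $(1+\log K)^d$ such sets.
\end{enumerate}
Arrays with $O(L)$ bits per entry translate the answers of substructures back to boxes.

\emph{Query algorithm.} First, for every $j$ and every coarse level $\ell$, query the slab structure of $I_\ell(q_j)$ and test the box returned. This finds $R^*$ if some interval $[\tau_j^*,u_j]$ contains a coarse level. Otherwise the class $c^*$ of $R^*$ lies in $[K]^d$ and satisfies
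\begin{equation}\label{eq:class}
\eta c_j^*\le u_j<\eta(c_j^*+1)\qquad\text{for all }j.
\end{equation}

We then search for $c^*$, starting from $\cA=[K]^d$. While $\cA\ne\emptyset$, apply Lemma~\ref{lem:groups} with $\sigma$ the identity. The bounding box of $Y$ is a union of at most $(2\log K)^d$ products of dyadic intervals. Let $Q$ be one containing the most elements of $Y$, let $p$ be its minimum point, and let $C=C_{\eta p}(q)$.
\begin{itemize}
\item If $C$ is not heavy, query $S(Q,C)$ recursively and delete $Y\cap Q$ from $\cA$.
\item If $C$ is heavy, look up the $(J\cup E,J',\emptyset)$-witness of $C_{\eta(p+\mathbf1)}(q)$. If there is none, delete $X$. Otherwise test the witness against $q$ and delete $Z$.
\end{itemize}
Consider the round in which $c^*$ is deleted. If it is deleted with $Y\cap Q$, then $\eta p\le u$ by \eqref{eq:class}, so $R^*\in S(Q,C)$ and is found. If it is deleted with $X$, then $c_j^*\le p_j$, and hence $u_j<\eta(p_j+1)$, for all $j\in J\cup E$. This contradicts Lemma~\ref{lem:test}(b). If it is deleted with $Z$, the same inequality holds for $j\in J'$, and the witness is $R^*$ by Lemma~\ref{lem:test}(c).

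\emph{Analysis.} The search has $O(\log^{d+1}K)$ rounds, and its decision tree has constant size. Thus there is a $P=O(\log^{d+1}K)$, with a hidden constant depending only on $d$, that bounds both the number of recursive calls of width $L'$ and the number of recursive structures receiving a part of any given input box. Fix $K$ so that $P\sqrt{2d/K}\le1/2$. Outside the base case we may assume $L'\le2dL/K$.

Let $S(L)$ be the number of bits per box, and let $N(L,x)$ be the number of invocations of width at least $x$, which is zero for $x>L$. By Lemma~\ref{lem:veb} and the induction on $d$,
\[S(L)\le P\,S(L')+O(L),\qquad N(L,x)\le P\,N(L',x)+O(\sqrt{L/x}).\]
By the choice of $K$, these solve to $S(L)=O(L)$ and $N(L,x)=O(\sqrt{L/x})$.
\end{proof}

\begin{theorem}\label{thm:other}
For every fixed $d$, point location among $n$ disjoint axis-aligned boxes in $\mathbb R^d$ can be solved with $O(n)$ words of space and $O(\log n)$ query time on the arithmetic pointer machine, or $O(1+\log_Bn)$ query cost in the I/O model.
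\end{theorem}

\begin{proof}
Reduce to rank space with balanced search trees or B-trees, and apply Lemma~\ref{lem:nested} with $L=O(\log n)$. Cut the resulting string into $O(n)$ chunks of $\lceil\log n\rceil$ bits. One further tree maps the index of a box to the box.

On the pointer machine, put the chunks at the leaves of a complete binary tree in which every node also points to its right neighbor at the same depth. An invocation of width $\ell$ holds a node of height $O(\ell)$ such that its string lies below that node and the neighbor. By descending from there, it can read a field, or find the node for a substructure, in $O(\ell)$ time. Each operation on $O(\ell)$-bit integers can be simulated in $O(\ell)$ time. Grouping the invocations by width, the total time is
\[\sum_{x=2^i\le L}O\bigl(x\sqrt{L/x}\bigr)=O(L)=O(\log n).\]

In the I/O model, store the chunks consecutively. Let $x=\max\{1,\delta\log B\}$, where the constant $\delta>0$ is so small that every structure of width less than $x$ has at most $B$ bits. Such a structure is loaded with $O(1)$ I/Os, after which all work inside it is free. Every invocation of width at least $x$ costs $O(1)$ I/Os, including the loading of the small structures it calls. This gives $O(1+\sqrt{\log_Bn})$ I/Os in addition to the B-tree searches.
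\end{proof}

\appendix

\section{On the Models}\label{app:models}

We use the three models of~\cite{cnrt}, always with word size $w\ge\log n$. The \emph{word RAM} has unit-cost arithmetic (including multiplication and division), comparisons, shifts, bitwise operations, and indirect addressing, and an input coordinate fits in a word. On the \emph{arithmetic pointer machine}~\cite{c88}, a record holds $O(1)$ pointers, input coordinates, and $w$-bit integers. Arithmetic, comparisons, and shifts are allowed on the integers, but a record can be reached only by following pointers. In the \emph{I/O model}, only transfers of $B$-word blocks are charged. In the last two models we access input coordinates only by comparisons. The optimality of Theorem~\ref{thm:other} refers to this setting, in which one-dimensional searching already costs $\Omega(\log n)$ and $\Omega(\log_Bn)$, respectively.

\section{Final Remarks}

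\subparagraph*{Dependence on the dimension.}
The constant $1/\gamma$ comes from Ramsey's theorem and grows very quickly with $d$. Our results are asymptotic, and we have not tried to optimize either this constant or the preprocessing time.

\subparagraph*{Rectangle stabbing.}
Disjointness enters the search through Lemma~\ref{lem:test}(c), and it cannot be dropped: for overlapping rectangles, the $\Omega(\log_wn)$ lower bound of~\cite{p11} applies already in the plane. The conjecture of~\cite{cnrt} that $O(\log_w^2n+k)$ time is optimal for 3-d rectangle stabbing with linear space is not addressed here.

\end{document}
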